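\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amssymb,amsthm,amsmath,enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\del}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\Sg}{\Sigma}
\DeclareMathOperator{\LM}{LM}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\im}{im}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Cobordism and Link Homotopy of 2-Spheres in 4-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

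\begin{document}

\begin{abstract}
We classify link maps of any number of 2-spheres in the 4-sphere up to link homotopy. The based link maps with $n$ components form a group, which we identify with the fourth homology of an explicit complex built from the reduced free group. For two components this recovers the theorem of Schneiderman--Teichner, without the disc embedding theorem. For three components we show that the equivariant self-intersection numbers are complete invariants, and for six or more we show that they are not. The proof classifies links of immersed surfaces up to a suitable cobordism relation, and then turns each cobordism into a link homotopy, one component at a time.
\end{abstract}
\maketitle

\section{Introduction}

A \emph{link map} in a 4-manifold $X$ is a map $f=(f_1,\dots,f_n)\colon S^2\sqcup\dots\sqcup S^2\to X$ whose components have pairwise disjoint images. A \emph{link homotopy} is a homotopy through link maps. We write $\LM_n$ for the set of link homotopy classes of $n$-component link maps in $S^4$.

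Connected surfaces in simply-connected 4-manifolds have been classified up to concordance through work of Kervaire \cite{Ker}, Sunukjian \cite{Sun} and Hellsten \cite{Hel}. Surfaces with several components behave differently. For example, Miller--Stees found infinitely many non-concordant links of null-homotopic spheres in $S^2\times S^2$ \cite{MS}. Link homotopy isolates the new phenomenon, since it ignores the knotting of each component and retains only the linking between them.

Milnor introduced link homotopy for classical links \cite{Mil}, and Habegger--Lin completed their classification \cite{HL}. In $S^4$, Fenn--Rolfsen found the first non-trivial link map \cite{FR}. Kirk defined invariants of two-component link maps and determined their range \cite{Kir}, and Koschorke studied homotopy-theoretic invariants for more components \cite{Kos}. Bartels--Teichner proved that every embedded link is link homotopically trivial \cite{BT}. Schneiderman--Teichner computed $\LM_2$, using Freedman's disc embedding theorem to show that Kirk's invariants are complete \cite{ST}. Stirling extended Kirk's invariants to three components \cite{Sti}. To our knowledge, no classification was known for any $n\geq3$.

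In this paper we give the classification for all $n$. Fix points $p_1,\dots,p_n$ in the interior of $D^2$. A \emph{based link map} consists of $n$ maps $I^2\to D^2\times I^2$ with disjoint images, the $i$th of which is the inclusion of $\{p_i\}\times I^2$ near the boundary. Their link homotopy classes rel.\ boundary form a monoid $\LM_n^b$ under stacking. Capping off with trivial discs gives a surjection $\LM^b_n\to\LM_n$.

Let $M$ be the \emph{reduced free group} on $x_1,\dots,x_n$, that is, the largest quotient of the free group in which the normal closure $A_i$ of each $x_i$ is abelian. Put
\[
G_i=M/A_i,\qquad U_i=\Z[G_i],\qquad I_i=\ker\big(U_i\to A_i,\ g\mapsto gx_ig^{-1}\big).
\]
Let $P_i\supset BM$ be the classifying space of the crossed module $U_i\to M$. Its only non-trivial homotopy groups are $\pi_1=G_i$ and $\pi_2=I_i$. Define
\[
\cB_n=P_1\cup_{BM}P_2\cup_{BM}\dots\cup_{BM}P_n .
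\]
The group $\Aut_C(M)$ of automorphisms taking each $x_i$ to a conjugate of itself acts on $\cB_n$. A based link map $f$ determines a map $S^4\to\cB_n$, which sends a neighbourhood of $f_i$ to $P_i$ and the exterior of $f$ to $BM$. We write $\kappa(f)$ for the image of the fundamental class.

\begin{mainthm}\label{A}
For every $n$, the map $\kappa\colon\LM^b_n\to H_4(\cB_n;\Z)$ is an isomorphism of groups. It induces a bijection
\[
\LM_n\xrightarrow{\ \cong\ }H_4(\cB_n;\Z)/\Aut_C(M).
\]
\end{mainthm}

Most of $\kappa$ is accounted for by self-intersection numbers. The complement of the components other than $f_i$ has a natural $G_i$-cover. The \emph{Kirk invariant} of $f_i$ is its equivariant self-intersection number in this cover,
\[
\sigma_i(f)=\sum_p\varepsilon_p\,(g_p+g_p^{-1}-2)\in\Z[G_i].
\]
Here $p$ runs over the double points of $f_i$, with signs $\varepsilon_p$ and double point loops $g_p$. Let $I_i^+\subset I_i$ be the subgroup fixed by the involution $g\mapsto g^{-1}$. Let $R_n$ be the free Lie algebra over $\Q$ on $x_1,\dots,x_n$, modulo all Lie monomials in which a generator is repeated. This is a finite-dimensional Lie algebra, and its homology is graded by the multidegree $d=(d_1,\dots,d_n)$.

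\begin{mainthm}\label{B}
For every $n$ there is an exact sequence
\[
0\to K_n\to\LM^b_n\xrightarrow{\ \sigma\ }\bigoplus_{i=1}^nI_i^+\to H_3(M;\Z)\Big/\sum_{i=1}^n\im H_3(A_i;\Z)\to0,
\]
in which $K_n$ is finitely generated and
\[
K_n\otimes\Q\cong\bigoplus_{d\in\{0,1,2\}^n}H_4(R_n)_d .
\]
The group $K_n$ is trivial if $n\leq3$, and infinite if $n\geq6$.
\end{mainthm}

When $n=2$, the group $M$ is the Heisenberg group, and $I_i^+=z\Z[z]$ with $z=2-t-t^{-1}$. The sequence becomes
\[
0\to\LM_2\to z\Z[z]\oplus z\Z[z]\to\Z\to0,
\]
which is the theorem of \cite{Kir,ST}. Theorems~\ref{A} and~\ref{B} also have the following consequence.

\begin{maincor}\label{C}
Two link maps $S^2\sqcup S^2\sqcup S^2\to S^4$ are link homotopic if and only if their Kirk invariants agree for some choice of basings. For each $n\geq6$, there are infinitely many link homotopy classes of $n$-component link maps in $S^4$ whose Kirk invariants all vanish.
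\end{maincor}

We do not determine $K_4$, $K_5$, or the torsion of $K_n$ for $n\geq4$.

Our proof of Theorem~\ref{A} follows the two-step plan of \cite{Sun,Hel}: one step classifies surfaces up to cobordism, and the other improves the cobordisms. Both steps work in any closed simply-connected 4-manifold $X$. Let $X^\circ$ be the complement of an open ball, and identify $\del X^\circ$ with $\del(D^2\times I^2)$. A \emph{coloured link} in $X^\circ$ consists of disjoint immersed oriented surfaces $\Sg_1,\dots,\Sg_n$ with $\del\Sg_i=\{p_i\}\times\del I^2$, together with a \emph{colouring}. This is a homomorphism $\varphi\colon\pi_1(X^\circ\setminus\Sg)\to M$ that is standard on the boundary and sends the meridians of $\Sg_i$ to conjugates of $x_i$. The surfaces $\Sg_i$ may be disconnected and may have any genus. A \emph{cobordism} of coloured links consists of disjoint singular 3-manifolds in $X^\circ\times I$, a product along $\del X^\circ\times I$, over whose complement the colourings extend.

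\begin{mainthm}\label{D}
Every coloured link in $X^\circ$ is cobordant to a coloured link of discs. Two coloured links of discs are cobordant if and only if they are link homotopic rel.\ boundary.
\end{mainthm}

\begin{mainthm}\label{E}
The space $\cB_n$ is 3-connected, and $\kappa$ is a bijection from the set of cobordism classes of coloured links in $X^\circ$ to $H_4(\cB_n;\Z)$.
\end{mainthm}

\begin{proof}[Proof of Theorem~\ref{A}]
By Lemma~\ref{exists}, a based link map has exactly one colouring. Theorems~\ref{D} and~\ref{E} for $X=S^4$ therefore show that $\kappa$ is a bijection. Stacking link maps stacks the associated maps to $\cB_n$, so $\kappa$ is additive. The statement about $\LM_n$ is the case $X=S^4$ of Proposition~\ref{unbased}.
\end{proof}

Since the answer in Theorem~\ref{E} does not depend on $X$, we also obtain the following; see Section~\ref{s:basing}.

\begin{maincor}\label{F}
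Let $X$ be a closed simply-connected 4-manifold. A link map in $X$ is link homotopic into a ball if and only if it admits a colouring. Two link maps in a ball are link homotopic in $X$ if and only if they are link homotopic in $S^4$.
\end{maincor}

\subsection{From cobordisms to link homotopies}
A generic cobordism is a sequence of finger moves, cusps, tubes and their inverses. In the forward direction each of these moves is supported near an arc, and removing an arc from a 4-manifold does not change its fundamental group. Finger moves and tubes can make the complement of the surfaces other than $\Sg_k$ have fundamental group exactly $G_k$. The Hurewicz theorem then replaces $\Sg_k$ by a disc, unique up to homotopy. This disc can be chosen away from any given arc, so the replacement commutes with all the moves. Repeating this for $k=1,\dots,n$ proves Theorem~\ref{D}.

The use of finger moves to impose Milnor's relations is taken from \cite{BT}, where singular concordances are converted into link homotopies. Teichner used surgery on singular Seifert manifolds to trivialise boundary link maps \cite{Tei}. Relating homologous surfaces by tubes goes back at least to \cite{BS}.

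\subsection{The classifying space}
Orr obtained link invariants by attaching 2-cells to the classifying space of a free nilpotent group along the meridians \cite{Orr}, and Fenn--Rourke--Sanderson constructed classifying spaces for embedded links coloured by a rack \cite{FRS}. The space $\cB_n$ is a relative of these in which self-intersections are allowed. A map to $P_i$ records a codimension 2 \emph{cycle} with coefficients in $\Z[G_i]$, rather than a submanifold. The vanishing of $\pi_3(\cB_n)$ is a restatement of the classification of classical string links up to link homotopy. It is the reason that the classification in dimension four is purely homological.

\subsection*{Conventions}
Manifolds are smooth and oriented, and meridians are positively oriented. Maps of manifolds are taken to be generic. Thus a surface in a 4-manifold has transverse double points, and a 3-manifold in a 5-manifold has double curves and cross-caps. Any link map or link homotopy can be approximated by a generic one. Homology has integer coefficients unless otherwise indicated. We fix $n$ and write $\cB=\cB_n$.

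\subsection*{Organisation}
Section~\ref{s:col} collects the basic facts about colourings. Theorem~\ref{D} is proved in Section~\ref{s:surgery} and Theorem~\ref{E} in Section~\ref{s:cob}. In Section~\ref{s:kirk} we derive the exact sequence of Theorem~\ref{B}, and in Section~\ref{s:kernel} we compute with $K_n$.

\section{Colourings}\label{s:col}

We use the following results from \cite{Mil} and \cite[\S1]{HL}. The group $M$ is torsion-free and nilpotent. It splits as $A_i\rtimes G_i$, where $G_i$ is the reduced free group on the $x_j$ with $j\neq i$. The module $A_i=U_i/I_i$ is the ring of non-commutative integer polynomials in variables $X_j$, $j\neq i$, modulo monomials with a repeated variable; here $x_j$ acts by left multiplication by $1+X_j$. In particular $A_i$ is free abelian of finite rank. Finally, the map $g\mapsto gx_ig^{-1}$ is injective on $G_i$.

\begin{definition}
Let $Z$ be a compact connected manifold of dimension $m\leq5$. A \emph{link} $Y=(Y_1,\dots,Y_n)$ in $Z$ consists of generic proper maps of compact $(m-2)$-manifolds with disjoint images. We call $i$ the \emph{colour} of $Y_i$. A \emph{colouring} is a homomorphism $\varphi\colon\pi_1(Z\setminus Y)\to M$ sending each meridian of $Y_i$ to a conjugate of $x_i$.
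\end{definition}

Where basepoints are inconvenient, we regard $\varphi$ as a principal $M$-bundle. Links in $X^\circ$ always have the standard boundary, and their colourings send the standard boundary meridians to the $x_i$. These colourings are therefore surjective.

Let $C_i$ be the complement of the $Y_j$ with $j\neq i$. A colouring induces $\varphi_i\colon\pi_1(C_i)\to G_i$, and hence a $G_i$-cover $\wt C_i$. A path from the basepoint to $Y_i$ determines a meridian, whose image under $\varphi$ is $gx_ig^{-1}$ for a unique $g\in G_i$. Since $A_i$ is abelian, $g$ depends only on the endpoint of the lifted path and on the sheet of $Y_i$ on which it ends. This label is locally constant, and takes each value once over each point of $Y_i$. The points with label $1$ form a lift of $Y_i$ to $\wt C_i$, which we call the \emph{preferred lift}.

\begin{lemma}\label{milnor}
Suppose that $Z$ is simply-connected and that each $Y_i$ is connected. Then every colouring is surjective, and its kernel is normally generated by finitely many commutators of two meridians of the same colour. Any two colourings differ by an element of $\Aut_C(M)$. In particular, such a link in $X^\circ$ has at most one colouring.
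\end{lemma}

\begin{proof}
Let $\bar\pi$ be the quotient of $\pi_1(Z\setminus Y)$ by all such commutators. It is generated by $n$ abelian normal subgroups, so it is nilpotent. It is normally generated by one meridian of each colour, so it is generated by them, and there is a surjection $M\to\bar\pi$. A colouring factors through $\bar\pi$. The composite $M\to\bar\pi\to M$ sends each $x_i$ to a conjugate, so it is surjective. It is then an automorphism, because finitely generated nilpotent groups are Hopfian. Hence each colouring induces an isomorphism $\bar\pi\to M$. Finitely many of the commutators suffice because $M$ is finitely presented.
\end{proof}

The next lemma is standard.

\begin{lemma}\label{exists}
Every based link map has exactly one colouring.
\end{lemma}

\begin{proof}
Let $E\subset D^2\times I^2$ be the exterior, and let $E_0$ be its intersection with the boundary sphere. By duality, $H_1(E,E_0)=0$ and $H_2(E,E_0)$ is generated by the Clifford tori of the double points. We extend the standard homomorphism on $\pi_1(E_0)$ over $E$ one step at a time, along the lower central series of $M$. Each obstruction is a homomorphism defined on $H_2(E,E_0)$. Its value on a Clifford torus is a commutator of two conjugates of the same $x_i$, and so is trivial. Uniqueness is Lemma~\ref{milnor}.
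\end{proof}

\section{Turning cobordisms into link homotopies}\label{s:surgery}

In this section we prove Theorem~\ref{D}. We first describe cobordism in terms of moves, and then remove the genus from one colour at a time.

\subsection{Moves}
Let $\Sg$ be a link in $X^\circ$. A \emph{forward move} of colour $i$ is a finger move of $\Sg_i$ through itself, the addition of an oriented tube to $\Sg_i$, or the addition of a local kink to $\Sg_i$ by a cusp homotopy. Finger moves and tubes are supported near a \emph{guiding arc}, which has its ends on $\Sg_i$ and is otherwise disjoint from $\Sg$. We regard the location of a cusp as a degenerate guiding arc.

Let $\mu$ and $\mu'$ be the meridians at the two ends of the arc, based using the arc. A finger move changes the fundamental group of the complement by adding the relation $[\mu,\mu']=1$. A tube adds the relation $\mu=\mu'$, and a cusp has no effect; see \cite[Chapter~1]{FQ} and \cite[\S4]{Sun}. A colouring therefore always passes through a finger move or a cusp. It passes through a tube exactly when $\varphi(\mu)=\varphi(\mu')$. Equivalently, the guiding arc lifts to a path between two points of the preferred lift. We call such a tube \emph{legal}, and we only use legal tubes. In the opposite direction, a colouring of the new link always pulls back to a colouring of the old one.

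A \emph{move} is an ambient isotopy rel.\ boundary, a forward move, or the inverse of a forward move. Link homotopy is generated by the moves other than tubes and their inverses.

\begin{lemma}\label{moves}
Two coloured links in $X^\circ$ are cobordant if and only if they are related by moves.
\end{lemma}

\begin{proof}
The trace of a move is a cobordism. Conversely, put a cobordism in general position with respect to the projection to $I$. The level sets inherit colourings, and they change by isotopy except at finitely many times. Cross-caps give cusps, and critical points on double curves give finger moves and their inverses. Critical points of index 1 and 2 on the 3-manifolds give legal tubes and their inverses.

A critical point of index 0 creates a small unknotted sphere of some colour $i$. Since $\varphi$ is surjective, there is a legal arc joining this sphere to $\Sg_i$ and missing the interior of the 3-ball that it bounds. Tubing along this arc gives back the previous coloured link, up to isotopy. So the creation of the sphere is the inverse of a tube. Index 3 is the same with time reversed.
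\end{proof}

\begin{lemma}\label{homologous}
Let $\Sg$ be a coloured link with $\Sg_k$ connected. Let $V\subset C_k$ be an open set containing $\Sg_k$, whose preimage $\wt V\subset\wt C_k$ is connected. Let $\Sg_k'\subset V$ be a connected surface with the same boundary as $\Sg_k$. Suppose that it has a lift which is homologous in $\wt V$, rel.\ boundary, to the preferred lift of $\Sg_k$. Then $\Sg'_k$ is obtained from $\Sg_k$ by moves of colour $k$ supported in $V$. In particular, the resulting link is coloured.
\end{lemma}

\begin{proof}
Oriented bordism agrees with homology in dimension two. So the two lifts cobound, rel.\ boundary, a 3-manifold mapping to $\wt V$, and we may take it to be connected. Decompose it into 1-handles and 2-handles. The successive levels are connected surfaces mapping to $\wt V$. They differ by homotopies, and by attaching or removing 1-handles. After a homotopy, a 1-handle projects to a thin tube along an embedded arc in $V$. This tube is legal because it lifts. The homotopies decompose into isotopies, finger moves, cusps and their inverses.
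\end{proof}

\subsection{Proof of Theorem~\ref{D}}
For $0\leq k\leq n$, let $\cL_k$ be the set of coloured links in $X^\circ$ for which $\Sg_1,\dots,\Sg_k$ are discs. A \emph{$k$-move} is any move other than a tube of colour at most $k$ or its inverse. Let $\approx_k$ be the equivalence relation on $\cL_k$ generated by $k$-moves. Then $\approx_0$ is cobordism by Lemma~\ref{moves}, and $\approx_n$ is link homotopy rel.\ boundary. Theorem~\ref{D} follows from the next proposition.

\begin{proposition}\label{step}
For $1\leq k\leq n$, the natural map $\cL_k/{\approx_k}\to\cL_{k-1}/{\approx_{k-1}}$ is a bijection.
\end{proposition}

\begin{proof}
We construct an inverse $S$. Call $\Sg\in\cL_{k-1}$ \emph{tame} if every $\Sg_i$ is connected and $\varphi_k\colon\pi_1(C_k)\to G_k$ is an isomorphism. A forward move preserves tameness, because the new $\pi_1(C_k)$ is a quotient of the old one through which $\varphi_k$ factors.

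\smallskip
\emph{Step 1: the definition for tame links.} If $\Sg$ is tame, then $\wt C_k$ is simply-connected. By the Hurewicz theorem there is a disc $f$ in $C_k$ whose lift is homologous rel.\ boundary to the preferred lift of $\Sg_k$. It is unique up to homotopy rel.\ boundary in $C_k$. Let $\Sg[f]$ be the result of replacing $\Sg_k$ by $f$. By Lemma~\ref{homologous}, this link is coloured and $\Sg[f]\approx_{k-1}\Sg$. By Lemma~\ref{milnor}, its colouring is unique. A homotopy of $f$ in $C_k$ is a sequence of $k$-moves, so the class
\[
S(\Sg)=[\Sg[f]]\in\cL_k/{\approx_k}
\]
is well defined. It is unchanged by ambient isotopy of $\Sg$.

\smallskip
\emph{Step 2: invariance for tame links.} Let $\Sg'$ be obtained from a tame link $\Sg$ by a forward $(k-1)$-move with guiding arc $\gamma$. We claim that $S(\Sg')=S(\Sg)$. If the move has colour $k$, then $C_k$ and the homology class of the preferred lift do not change, so the same disc $f$ serves for both links.

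Suppose that the move has colour $j\neq k$. Let $V\subset C_k$ be the complement of a thin closed neighbourhood of $\gamma$ that supports the move. Then $\Sg_k\subset V$, and $\pi_1(V)\cong\pi_1(C_k)\cong G_k$ by general position. We may therefore choose $f$ inside $V$, with its lift homologous to that of $\Sg_k$ already in $\wt V$. The set $V$ also lies in the complement $C'_k$ for $\Sg'$, so this disc serves for both $\Sg$ and $\Sg'$.

The link $\Sg'[f]$ is obtained from $\Sg[f]$ by the original move along $\gamma$. If this is a tube, then $j>k$. It is still legal: by Lemma~\ref{homologous}, we pass from $\Sg$ to $\Sg[f]$ by moves supported in $V$, and these do not alter the colouring near $\gamma$. So it is a $k$-move, and the claim follows.

\smallskip
\emph{Step 3: arbitrary links.} Every $\Sg\in\cL_{k-1}$ can be made tame by forward $(k-1)$-moves along a finite system $\beta$ of disjoint arcs with ends on $\Sg$. Indeed, $\varphi$ is surjective, so we can connect each disconnected $\Sg_i$ by legal tubes. Lemma~\ref{milnor}, applied to the link with colour $k$ omitted, then shows that finitely many finger moves kill $\ker\varphi_k$. Their arcs can be chosen away from the tubes, since the tubes only replace $\pi_1(C_k)$ by a quotient. Write $\Sg_\beta$ for the resulting tame link, and put $S(\Sg)=S(\Sg_\beta)$.

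Two such systems $\beta$ and $\beta'$ can be made disjoint by a small perturbation. Step 2 then gives
\[
S(\Sg_\beta)=S(\Sg_{\beta\cup\beta'})=S(\Sg_{\beta'}),
\]
so $S(\Sg)$ is well defined. If $\Sg'$ is obtained from $\Sg$ by a forward $(k-1)$-move, choose $\beta$ disjoint from its guiding arc. Then $\Sg'_\beta$ is obtained from the tame link $\Sg_\beta$ by the same move, and Step 2 gives $S(\Sg')=S(\Sg)$. Hence $S$ descends to $\cL_{k-1}/{\approx_{k-1}}$.

By construction, $S(\Sg)$ is represented by a link that is $\approx_{k-1}$-equivalent to $\Sg$. If $\Sg$ already lies in $\cL_k$, then the taming moves are $k$-moves and we may take $f=\Sg_k$. So $S(\Sg)=[\Sg]$ in this case, and $S$ is the required inverse.
\end{proof}

\section{Cobordism of coloured links}\label{s:cob}

In this section we prove Theorem~\ref{E} by a Pontryagin--Thom construction, and then pass from based to unbased link maps.

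\subsection{Adapted maps}
The splitting $M=A_i\rtimes G_i$ gives a concrete model for $P_i$. Regard $U_i\to A_i$, $u\mapsto\bar u$, as a chain complex in degrees 2 and 1. The associated simplicial abelian group is a $K(I_i,2)$. It contains $K(A_i,1)$, with quotient $K(U_i,2)$. Taking homotopy orbits under $G_i$ gives $P_i$ and its subspace $BM$.

Thus, once a map from a simplicial complex to $BG_i$ is fixed, its lifts to $P_i$ are described by pairs of cochains with local coefficients
\begin{equation}\label{cochains}
c\in C^1(-;A_i),\qquad t\in Z^2(-;U_i),\qquad\delta c=\bar t .
\end{equation}
The lift lies in $BM$ where $t=0$, and there $c$ is the $A_i$-coordinate of an $M$-valued cocycle. For $u\in C^1(-;U_i)$, replacing $(c,t)$ by $(c+\bar u,t+\delta u)$ changes the lift by a homotopy. This homotopy is constant on any subcomplex on which $u$ vanishes. The cocycle $t$ defines a class $\tau_i\in H^2(P_i,BM;U_i)$.

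\begin{definition}
Let $(Y,\varphi)$ be a coloured link in $Z$, and let $N_i$ be disjoint regular neighbourhoods of the images of the $Y_i$. Write $\del_1N_i=N_i\cap\del Z$, and let $\del_0N_i$ be the rest of $\del N_i$. A map $h\colon Z\to\cB$ is \emph{adapted} to $(Y,\varphi)$ if:
\begin{enumerate}[label=(\roman*)]
\item it sends the exterior of $\bigcup_iN_i$ to $BM$, inducing $\varphi$; and
\item it sends $N_i$ to $P_i$, and $h^*\tau_i\in H^2(N_i,\del_0N_i;U_i)$ is Poincar\'e dual to the preferred lift of $Y_i$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{PT}
Let $Z$ have dimension $m\leq5$.
\begin{enumerate}[label=(\roman*)]
\item Let $(Y,\varphi)$ be a coloured link in $Z$. Any map on $\del Z$ adapted to its boundary extends to an adapted map on $Z$.
\item Let $h\colon Z\to\cB$ be a map whose restriction to $\del Z$ is adapted to a given coloured link. Then $h$ is homotopic rel.\ $\del Z$ to a map adapted to a coloured link with that boundary.
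\end{enumerate}
\end{proposition}

\begin{proof}
We use the following observation twice. Let $N\subset Z$ be a compact codimension 0 submanifold for which $\del_1N$ is a regular neighbourhood of an $(m-3)$-complex. Then $H_{m-2}(\del_1N)=0$ with any coefficients. By duality and the sequence of the triple,
\begin{equation}\label{inj}
H^2(N,\del N)\to H^2(N,\del_0N)\quad\text{is injective.}
\end{equation}

For (i), extend the map over the exterior using $\varphi$, and extend its composite to $BG_i$ over $N_i$ using $\varphi_i$. The cochains \eqref{cochains} are now given on $\del N_i$. Extend $t$ to a cocycle on $(N_i,\del_0N_i)$ dual to the preferred lift, and extend $c$ arbitrarily. The cocycle $\delta c-\bar t$ vanishes on $\del N_i$. It also evaluates to zero on each normal disc of $Y_i$, since both terms give the image of the meridian under $\varphi$. The normal discs detect
\[
H^2(N_i,\del_0N_i;A_i)\cong H_{m-2}(N_i,\del_1N_i;A_i),
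\]
because $N_i$ retracts onto the $(m-2)$-dimensional image of $Y_i$. By \eqref{inj}, we can correct $c$ rel.\ $\del N_i$ so that $\delta c=\bar t$.

For (ii), deform a neighbourhood of $BM$ in $\cB$ into $BM$, preserving each $P_i$. After this the sets $h^{-1}(P_i\setminus BM)$ have disjoint closures. On $\del Z$ this is a homotopy through adapted maps, which can be undone in a collar at the end. We obtain disjoint compact codimension 0 submanifolds $W_i$ that map to $P_i$, and whose exterior maps to $BM$. We take $\del_1W_i$ to be the given regular neighbourhood in $\del Z$.

The class $h^*\tau_i$ is dual to a class in $H_{m-2}(\wt W_i,\del_1\wt W_i)$, whose boundary is the class of the given preferred lift. Oriented bordism agrees with homology in dimensions at most three. So this class is represented by a manifold $Y_i\to\wt W_i$ with the given boundary, and we make its projection generic. Let $t'$ be a cocycle dual to $Y_i$, supported in a regular neighbourhood $N_i$ of its image, and equal to $t$ on $\del W_i$. By \eqref{inj}, we have $t'=t+\delta u$ for some $u$ vanishing on $\del W_i$.

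Replace $(c,t)$ by $(c+\bar u,t')$. The new map sends the exterior of $\bigcup_iN_i$ to $BM$. By \eqref{cochains}, a meridian based using the chosen lift of $Y_i$ is sent to $x_i$. So the new map defines a colouring, the chosen lift is the preferred one, and the map is adapted.
\end{proof}

Applying (i) to $Z\times I$ shows that adapted maps are unique up to homotopy, and that cobordant links give homotopic maps. For a coloured link in the closed manifold $X$ with adapted map $h$, we define
\[
\kappa=h_*[X]\in H_4(\cB).
\]
For a coloured link in $X^\circ$, we first cap off with the trivial discs $\{p_i\}\times I^2$.

\subsection{Proof of Theorem~\ref{E}}
\begin{lemma}\label{conn}
The space $\cB$ is 3-connected.
\end{lemma}

\begin{proof}
It is simply-connected because the subgroups $A_i$ generate $M$. The groups $H_2(P_i,BM)\cong\Z$ together map isomorphically onto $H_1(M)\cong\Z^n$, so $H_2(M)\to H_2(\cB)$ is surjective. By Hopf's formula, $H_2(M)$ is generated by tori lying in the subgroups $A_i$. The map $BA_i\to P_i$ is null-homotopic, since $U_i\to A_i$ splits as a map of abelian groups. Hence $H_2(\cB)=0$.

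For $\pi_3$, take $Z=D^2\times I$, and choose a product map adapted to the trivial string link with its standard colouring. It suffices to show that any map $Z\to\cB$ with the same boundary values is homotopic to this one rel.\ boundary. By Proposition~\ref{PT}(ii), we may assume that the map is adapted to a coloured tangle. Each colour consists of one arc and some circles. Join each circle to the arc of its colour by a band whose two end meridians have the same image in $M$. The colouring extends over the trace of these band moves.

We now have a string link with a colouring that is standard at both ends. So this string link induces the identity automorphism of $M$. Habegger--Lin proved that a string link with this property is link homotopic to the trivial one \cite[\S1]{HL}. The colouring extends over the trace of the link homotopy, since a crossing change within one colour imposes only a relation $[\mu,\mu']=1$. Proposition~\ref{PT}(i) now provides the required homotopy.
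\end{proof}

\begin{proof}[Proof of Theorem~\ref{E}]
Fix an adapted map on $\del X^\circ$. Apply Proposition~\ref{PT} to $X^\circ$ and to $X^\circ\times I$. It identifies cobordism classes of coloured links with homotopy classes rel.\ boundary of extensions $X^\circ\to\cB$. By Lemma~\ref{conn} and obstruction theory, these extensions are classified by their difference from a fixed one, which can be any element of
\[
H^4(X^\circ,\del X^\circ;\pi_4(\cB))\cong\pi_4(\cB)\cong H_4(\cB).
\]
The difference between two extensions is the difference between their values of $\kappa$.
\end{proof}

\subsection{Change of basing}\label{s:basing}
Let $\alpha\in\Aut_C(M)$, and write $\alpha(x_i)=g_ix_ig_i^{-1}$ with $g_i\in G_i$. Together with $\alpha$, the map $u\mapsto\alpha(u)g_i$ on $U_i$ is an automorphism of the crossed module $U_i\to M$. This defines the action of $\Aut_C(M)$ on $\cB$. If $h$ is adapted to $(f,\varphi)$, then $\alpha h$ is adapted to $(f,\alpha\varphi)$. Therefore
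\begin{equation}\label{equiv}
\kappa(f,\alpha\varphi)=\alpha_*\kappa(f,\varphi).
\end{equation}

\begin{proposition}\label{unbased}
The invariant $\kappa$ is a bijection from the set of link homotopy classes of link maps in $X$ that admit a colouring to $H_4(\cB)/\Aut_C(M)$. Every link map in $S^4$ admits a colouring.
\end{proposition}

\begin{proof}
By Lemma~\ref{milnor} and \eqref{equiv}, the orbit of $\kappa(f,\varphi)$ does not depend on $\varphi$. A link homotopy carries a colouring along with it, so the orbit is a link homotopy invariant. Every orbit occurs, by Theorems~\ref{D} and~\ref{E}.

Given any link map $f$, join a basepoint to its components by disjoint arcs, and remove a regular neighbourhood of this tree. Up to isotopy, this presents $f$ as a link of discs in $X^\circ$ capped off with trivial discs. For $X=S^4$, Lemma~\ref{exists} then gives a colouring. If a colouring $\varphi$ is given, it is surjective, so the arcs can be chosen to make their meridians map to $x_1,\dots,x_n$. We then obtain a coloured link of discs with invariant $\kappa(f,\varphi)$.

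Now suppose that $f$ and $f'$ determine the same orbit. By \eqref{equiv}, we can choose their colourings so that the invariants are equal. The corresponding links of discs are link homotopic by Theorems~\ref{E} and~\ref{D}, and hence so are $f$ and $f'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{F}]
A link map in a ball admits a colouring. Its adapted map can be chosen constant outside the ball, so $\kappa$ has the same value in $X$ as in $S^4$. Now compare the bijections of Proposition~\ref{unbased} for $X$ and for $S^4$.
\end{proof}

\section{The Kirk invariants}\label{s:kirk}

We now compute $H_4(\cB)$ from the exact sequence of the pair $(\cB,BM)$. By excision and Lemma~\ref{conn}, this reads
\begin{equation}\label{les}
\bigoplus_iH_5(P_i,BM)\to H_4(M)\to H_4(\cB)\to\bigoplus_iH_4(P_i,BM)\to H_3(M)\to0.
\end{equation}
In the next two lemmas we fix $i$ and omit it from the notation. We write $\Gamma^jU$ for the divided powers of $U$.

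\begin{lemma}\label{relative}
There is an exact sequence
\[
0\to(\Lambda^3A)_G\to H_4(P,BM)\to I^+\to0.
\]
The composite $(\Lambda^3A)_G\to H_4(P,BM)\to H_3(M)$ is induced by the inclusion $A\subset M$. The image of $\kappa(f)$ in $I^+$ is the Kirk invariant.
\end{lemma}

\begin{proof}
Let $P'$ be the homotopy orbit space of $G$ acting on $K(U,2)$. There is a fibration $P\to P'$ with fibre $BA$, and the preimage of the zero section $BG$ is $BM$. The homology of $K(U,2)$ is $\Gamma^jU$ in degree $2j$. For $j\geq1$ this is a free $\Z[G]$-module, because the torsion-free group $G$ acts freely on the non-empty finite multisets in $G$. The Serre spectral sequence converging to $H_*(P,BM)$ therefore has
\begin{equation}\label{serre}
E^2_{2j,q}=(\Gamma^jU\otimes\Lambda^qA)_G\qquad(j\geq1),
\end{equation}
and no other terms. Over $K(U,2)$, the fibration is the principal torus bundle classified by $U\to A$. So $d^2$ is the Koszul differential, which applies $U\to A$ to one factor and multiplies the result into $\Lambda^*A$.

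Only $E_{2,2}$ and $E_{4,0}$ have total degree four. The Koszul sequence
\[
\Gamma^2U\otimes A\to U\otimes\Lambda^2A\to\Lambda^3A\to0
\]
is exact, and remains exact on taking coinvariants. Hence $E^\infty_{2,2}=(\Lambda^3A)_G$. The element $1\otimes a\wedge b$ is represented by a map of $D^2\times T^2$ whose boundary is the 3-torus $x_i\wedge a\wedge b$. This proves the statement about the composite.

The inclusion $\Gamma^2U\subset U\otimes U$ and the map $g\otimes g'\mapsto g^{-1}g'$ identify $(\Gamma^2U)_G$ with the elements of $U$ fixed by the involution. Under this identification, $d^2\colon E^2_{4,0}\to E^2_{2,1}=A$ is the restriction of $U\to A$. So $E^\infty_{4,0}=I^+$. The map to $E^\infty_{4,0}$ is evaluation of $\tau\cup\tau$. For an adapted map, $\tau$ pulls back to the dual of the preferred lift, so this evaluation is the equivariant self-intersection number.
\end{proof}

The Mal'cev Lie algebra of $M$ is generated by the elements $\log x_i$, subject to the condition that each generates an abelian ideal. It is therefore $R_n$, and $H_*(M;\Q)\cong H_*(R_n)$ by Nomizu's theorem \cite{Nom}. Let $\psi$ be the endomorphism of $M=A\rtimes G$ that doubles $A$ and fixes $G$. It acts by $2^{d_i}$ in multidegree $d$.

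It also acts by $2^q$ on the term $H_p(G;\Lambda^qA)$ of the Lyndon--Hochschild--Serre spectral sequence. That spectral sequence therefore degenerates rationally, and $q=d_i$. Let $F_i\subset H_4(M)$ be the part of the associated filtration with $p\leq1$. It consists of the classes supported over the 1-skeleton of $BG_i$, and
\begin{equation}\label{weights}
F_i\otimes\Q=\bigoplus_{d_i\geq3}H_4(R_n)_d .
\end{equation}

\begin{lemma}\label{kernel}
The kernel of $H_4(M)\to H_4(P_i)$ contains $F_i$ as a subgroup of finite index.
\end{lemma}

\begin{proof}
Take a cell structure on $BG$ with one vertex. Let $T=BA$ be the fibre over this vertex, and let $Y\sub\mkern-1mu$%
\ be the preimage of the 1-skeleton in $BM$. The map $T\to P$ is null-homotopic. So $Y\to P$ factors up to homotopy through $Y/T$, which is a wedge of circles and suspensions of $T$. Each suspension is simply-connected, so its map to $P$ lifts to $K(I,2)$. The group $H_4(K(I,2))=\Gamma^2I$ is detected by cup products, and these vanish in a suspension. Hence $F_i$ maps to zero.

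Conversely, the kernel is the image of $H_5(P,BM)$. The map $\psi$ extends to $P$ by doubling $U$, and it acts on \eqref{serre} by $2^{j+q}$. In total degree five, $j+q$ is 3 or 4. By \eqref{weights}, the kernel is rationally contained in $F_i$.
\end{proof}

\begin{proposition}\label{sequence}
The sequence in Theorem~\ref{B} is exact, with $K_n=\ker\sigma$. The group $K_n$ is finitely generated, and $K_n\otimes\Q$ is as stated there. Moreover, $K_n=0$ provided that each $(\Lambda^3A_i)_{G_i}$ is torsion-free and $H_4(M)=\sum_iF_i$.
\end{proposition}

\begin{proof}
Exactness follows from Theorem~\ref{A}, Lemma~\ref{relative} and \eqref{les}. These also give an exact sequence
\[
\bigoplus_iH_5(P_i,BM)\to H_4(M)\to K_n\to\bigoplus_i(\Lambda^3A_i)_{G_i}\to H_3(M),
\]
so $K_n$ is finitely generated.

The last map is rationally injective. Indeed, $(\Lambda^3A_i)_{G_i}\otimes\Q$ is the part of $H_3(R_n)$ with $d_i=3$. The module $A_i$ is generated by $x_i$, so this part is spanned by classes $x_i\wedge a\wedge b$. These have degree at most two in every other variable. Different values of $i$ therefore occupy different multidegrees. The remaining assertions now follow from Lemma~\ref{kernel} and \eqref{weights}.
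\end{proof}

\section{The kernel of the Kirk invariants}\label{s:kernel}

If $n\leq2$, then $\Lambda^3A_i=0$ and $H_4(M)=0$, so $K_n=0$. In this section we treat $n\geq6$ and $n=3$, which completes the proof of Theorem~\ref{B}.

\subsection{Six or more components}
\begin{proposition}\label{six}
If $n\geq6$, then $K_n$ is infinite.
\end{proposition}

\begin{proof}
Since $R_6$ is a retract of $R_n$, it suffices to find a non-zero class in $H_4(R_6)$ of multidegree $(2,\dots,2)$. Index the six generators $x_{ab}$ by the edges of the complete graph on $\{1,2,3,4\}$. For each vertex $a$, let $v_a$ be a bracket of the three generators at $a$:
\[
v_1=[x_{13},[x_{14},x_{12}]],\quad v_2=[x_{23},[x_{24},x_{12}]],\quad
v_3=[x_{13},[x_{23},x_{34}]],\quad v_4=[x_{14},[x_{24},x_{34}]].
\]
Any two of these share a generator, so they commute. Hence $v_1\wedge v_2\wedge v_3\wedge v_4$ is a cycle, and it has multidegree $(2,\dots,2)$.

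Let $\mathfrak a$ be the ideal generated by $x_{12}$. As in Section~\ref{s:col}, identify it with polynomials in the other generators, modulo monomials with a repeated variable. The part of $H_2(R_6)$ of degree two in $x_{12}$ is the module of coinvariants of $\Lambda^2\mathfrak a$. Let $u\mapsto u^*$ be the anti-automorphism that negates each variable. The map $u\wedge v\mapsto u^*v-v^*u$ factors through the coinvariants, and it sends $v_1\wedge v_2$ to
\[
X_{14}X_{13}X_{23}X_{24}-X_{24}X_{23}X_{13}X_{14}\neq0.
\]
So there is a homogeneous 2-cocycle $\theta$, of degree two in $x_{12}$, with $\theta(v_1\wedge v_2)\neq0$. In the same way there is a 2-cocycle $\theta'$ with $\theta'(v_3\wedge v_4)\neq0$. For degree reasons, $\theta$ vanishes on $v_a\wedge v_b$ unless $\{a,b\}=\{1,2\}$. Therefore
\[
(\theta\cup\theta')(v_1\wedge v_2\wedge v_3\wedge v_4)=\theta(v_1\wedge v_2)\,\theta'(v_3\wedge v_4)\neq0.\qedhere
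\]
\end{proof}

\subsection{Three components}
Let $n=3$, and call the generators $x,y,z$. Write $A=A_x$. The group $G=G_x$ is the Heisenberg group on $y$ and $z$, with centre generated by $c=[y,z]$. The module $A$ has basis
\[
a_0=x,\qquad a_1=[y,x],\qquad a_2=[z,x],\qquad p=[y,a_2],\qquad q=[z,a_1].
\]
The operator $y-1$ sends $a_0\mapsto a_1$ and $a_2\mapsto p$. The operator $z-1$ sends $a_0\mapsto a_2$ and $a_1\mapsto q$. Each kills the other basis elements. We denote exterior products by juxtaposition, and verify the two hypotheses of Proposition~\ref{sequence}.

\begin{lemma}\label{three1}
The group $(\Lambda^3A)_G$ is free abelian of rank three.
\end{lemma}

\begin{proof}
The non-zero images of basis elements of $\Lambda^3A$ under $y-1$ are
\[
a_0a_1p,\qquad a_1a_2p,\qquad a_1pq,\qquad a_1a_2q+a_0pq+a_1pq.
\]
The images under $z-1$ are obtained by exchanging $a_1$ with $a_2$, and $p$ with $q$. Together they span the summand generated by all the basis elements except $a_0a_1a_2$, $a_0a_1q$ and $a_0a_2p$.
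\end{proof}

\begin{lemma}\label{three2}
We have $H_4(M)=F_x+F_y+F_z$.
\end{lemma}

\begin{proof}
The space $BM$ is a closed 8-dimensional nilmanifold, fibred over the 3-manifold $BG$ with fibre $T^5$. A subgroup of Hirsch length four has a fundamental class in $H_4(M)$, which we denote by the subgroup itself. If the image of the subgroup in $G_y$ is cyclic or trivial, then its class lies in $F_y$, and similarly for $x$ and $z$.

Consider the spectral sequence of the fibration. Its term $H_3(G;A)=A^G$ is generated by the images of $G\times\langle p\rangle$ and $G\times\langle q\rangle$, which lie in $F_y\cap F_z$. Let $F'$ be the kernel of $H_4(M)\to H_3(G;A)$, and put $V=\Lambda^2A$. Then
\[
F'/F_x\subset H_2(G;V)\cong H^1(G;V).
\]

\smallskip
\emph{Step 1: the group $H^1(G;V)$.} Grade $V$ by total degree in $y$ and $z$. A crossed homomorphism $d\colon G\to V$ is determined by $(u,v)=(d(y),d(z))$. Its lowest-degree part is a cocycle for the Lie ring of $G$, which acts on $V$ by derivations. That is, it satisfies
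\[
y\cdot w=c\cdot u\quad\text{and}\quad z\cdot w=c\cdot v,\qquad\text{where }w=y\cdot v-z\cdot u .
\]
Here $c\cdot a_0=p-q$, and $c$ kills the other basis elements of $A$. We solve these equations in each degree.
\begin{enumerate}
\item For $u,v\in\langle a_0a_1,a_0a_2\rangle$, the only solution is zero.
\item For $u,v\in\langle a_1a_2,a_0p,a_0q\rangle$, write $v=\beta\,a_1a_2+\gamma\,a_0p+\delta\,a_0q$. The equations are $\beta+2\gamma+\delta=0$ and the symmetric condition on $u$. The coboundaries are spanned by $(0,a_0q-a_1a_2)$ and $(a_0p+a_1a_2,0)$, which are independent. So the class of a cocycle is determined by $\gamma$ and by the coefficient $\gamma'$ of $a_0q$ in $u$.
\item For $u,v\in\langle a_1p,a_1q,a_2p,a_2q\rangle$, every pair is a cocycle. The coboundaries are spanned by $(a_1p,-a_2q)$, $(a_1p,a_2p)$ and $(a_1q,a_2q)$. The quotient is free, with basis
\begin{equation}\label{five}
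(0,a_1p),\quad(0,a_1q),\quad(0,a_2p),\quad(a_2p,0),\quad(a_2q,0).
\end{equation}
\item For $u,v\in\langle pq\rangle$, every pair is a coboundary.
\end{enumerate}
The five pairs \eqref{five} define crossed homomorphisms of the group $G$ itself. They are Poincar\'e dual to the classes of the subgroups
\[
\langle y,c,a_1,p\rangle,\quad\langle y,c,a_1,q\rangle,\quad\langle y,c,a_2,p\rangle,\quad\langle z,c,a_2,p\rangle,\quad\langle z,c,a_2,q\rangle.
\]
The first three of these lie in $F_y$, and the last two lie in $F_z$. Subtracting leading terms successively shows that they form a basis for the kernel of $(\gamma,\gamma')\colon H^1(G;V)\to\Z^2$. In particular, $H_4(M)/F_x$ is torsion-free, and $\langle y,c,a_2,p\rangle$ is primitive in it.

It remains to find classes in $(F_y+F_z)\cap F'$ on which $(\gamma,\gamma')$ takes the values $(\pm1,0)$ and $(0,\pm1)$.

\smallskip
\emph{Step 2: duality.} The endomorphism $\psi$ induces a self-covering of $BM$ of degree $2^5$. So the intersection form pairs the part of $H_4(M;\Q)$ of degree $d_i$ in $x_i$ only with the part of degree $5-d_i$. By \eqref{weights}, each $F_i\otimes\Q$ is therefore its own annihilator. Step 1 and symmetry show that $H_4(M)/F_i$ is torsion-free, so $F_i$ is its own annihilator integrally.

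Consider the classes
\[
N=\langle z,a_1,a_2,q\rangle\in F_z,\qquad N'=\langle y,a_1,a_2,p\rangle\in F_y .
\]
The class $N$ lies over the loop $z$ in $BG$, with fibre the torus $a_1a_2q$. So its intersection number with a class in $F'$ is the coefficient of $a_0p$ in $d(z)$, up to sign. This is $\pm\gamma$. Similarly, intersection with $N'$ gives $\pm\gamma'$.

The automorphism $x\mapsto y\mapsto z\mapsto x$ takes $F_x$ to $F_y$, and takes $\langle y,c,a_2,p\rangle$ to $N$. Hence $N$ is primitive in $H_4(M)/F_y$. The intersection form on $H_4(M)$ modulo torsion is unimodular, so there is a class $\xi$ that annihilates $F_y$ and has $\xi\cdot N=1$. Then $\xi\in F_y$.

Subtract multiples of $G\times\langle p\rangle$ and $G\times\langle q\rangle$ to arrange that $\xi\in F'$. These classes lie in $F_y\cap F_z$, so we still have $\xi\in F_y$ and $\xi\cdot N=1$. Also $\xi\cdot N'=0$, since $N'\in F_y$. Thus $(\gamma,\gamma')(\xi)=(\pm1,0)$. Exchanging $y$ and $z$ gives the other class.
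\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
The exact sequence and the description of $K_n\otimes\Q$ are Proposition~\ref{sequence}. The case $n\leq2$ was noted above. Lemmas~\ref{three1} and~\ref{three2} give $K_3=0$, and Proposition~\ref{six} covers $n\geq6$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
If two three-component link maps have basings with equal Kirk invariants, then they are link homotopic, because $K_3=0$. Conversely, a link homotopy carries a colouring of one link map to a colouring of the other with the same Kirk invariants. Every colouring comes from a basing, as in the proof of Proposition~\ref{unbased}.

An element $\alpha\in\Aut_C(M)$ replaces $\sigma_i$ by $g_i^{-1}\alpha(\sigma_i)g_i$. So $\Aut_C(M)$ preserves $K_n$, and acts on it by group automorphisms. For $n\geq6$, choose an element of $K_n$ of infinite order. Its positive multiples have distinct divisibilities in the finitely generated free abelian group $K_n/\text{torsion}$, and so lie in distinct orbits. By Theorem~\ref{A}, they give distinct elements of $\LM_n$.
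\end{proof}

\end{document}
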